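\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ph}[1]{\mathsf{#1}}
\newcommand{\cF}{\mathcal F}
\newcommand{\E}{\mathbb E}

\begin{document}

\title[Proof of the arctic curves of the twenty-vertex model]{Proof of the Arctic Curves of the Twenty-Vertex Model with Domain Wall Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Debin, Di Francesco and Guitter used the heuristic tangent method to predict the arctic curve of the twenty-vertex model with domain wall boundaries, for a three-parameter family of integrable weights. We prove their prediction for the whole family, and we also determine the curve in the critical and antiferroelectric regimes. With exponentially high probability the six predicted regions are frozen, and no other macroscopic region is. The proof sweeps an auxiliary line through the lattice by Yang--Baxter moves. This turns the tangent method into a coupling and requires no stochastic monotonicity. It also gives the arctic curve of the domain wall six-vertex model for all $\Delta<1$.
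\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The 20V model with domain wall boundaries}
The twenty-vertex (20V) model is the ice model of the triangular lattice \cite{Kel,Bax}. We study it on the vertex set $\{1,\dots,n\}^2$. Each vertex lies on a horizontal line, a vertical line and a diagonal line $x+y=\mathrm{const}$, and we call these three families $H$, $V$ and $D$. Every edge is occupied or empty. At each vertex, as many occupied edges arrive from the west, northwest and north as leave to the east, southeast and south. The occupied edges therefore form osculating paths.

The two outermost edges of a line are its \emph{legs}. The domain wall boundary conditions (DWBC) of \cite{DFG} are as follows:
\begin{itemize}
\item an $H$ line has its left leg occupied and its right leg empty;
\item a $V$ line has its top leg empty and its bottom leg occupied;
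\item the diagonal $x+y=k+1$ has both legs occupied if $k\le m$, and both empty otherwise.
\end{itemize}
Here $m=n$ for DWBC1 and $m=n-1$ for DWBC2. A configuration has probability proportional to the product of its vertex weights, given in Section~\ref{sec:weights}.

There are six \emph{frozen phases}. In each, all vertices have the same type, and we name the phase after its occupied lines: $\ph E$ (none), $\ph V$, $\ph H$, $\ph{HDV}$, $\ph{HD}$, $\ph{DV}$. We write $X^*$ for the phase complementary to $X$.

\subsection{The arctic curve and the tangent method}
For large $n$ these phases are expected to fill six regions around a disordered one. The interface is the \emph{arctic curve}. Debin, Di Francesco and Guitter \cite[Theorem 5.1]{DDFG} computed it for the integrable weights of the disordered regime. It consists of a ``normal'', a ``shear'' and a ``final'' portion, and of their images under a half-turn. The computation rests on the tangent method of Colomo and Sportiello \cite{CS}, which assumes that a path pulled out of the system leaves the curve along a tangent. The antiferroelectric regime was left open \cite[Section 8.3]{DDFG}.

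Rigorous results away from free fermions concern the six-vertex (6V) model, with weights $a,b,c$ and $\Delta=(a^2+b^2-c^2)/(2ab)$. Its curve was predicted in \cite{CP,CPZ}. Aggarwal \cite{Agg} justified the tangent method for $a=b=c$. Liao and Zhang \cite{LZ} proved the curve, with Airy fluctuations, for $c\ge\max(a,b)$, and they name the 20V model as a future direction. Both proofs use stochastic monotonicity, and their weights satisfy $\Delta\le1/2$. Bufetov \cite{Buf} has announced the full limit shape for $\Delta\le1/2$, $\Delta\ne-1$. We know of no earlier proof for the 20V model, even with uniform weights.

Our main result, Theorem~\ref{thm:main}, establishes the 20V arctic curve for all integrable weights with $\Delta<1$. It covers all portions, including the cusps, where a frozen region is squeezed between two families of paths. It also excludes macroscopic frozen patches inside the curve. Theorem~\ref{thm:6V} is the corresponding 6V statement, which appears to be new for $1/2<\Delta<1$.

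Instead of pulling a path out, we couple the configuration to a second one whose paths interlace with it. Each new path is a random walk reflected between two old paths. The place where it reaches the boundary can be computed, and this locates the old paths.

Several ingredients come from earlier work. Random Yang--Baxter moves are the bijectivisation of Bufetov and Petrov \cite{BP}, used for 20V enumeration in \cite{Yos}. Reflection between interlacing paths goes back to Warren \cite{War}. Liao and Zhang \cite{LZ} probe the 6V frozen corner with an independent walk. Following Sportiello \cite{Spo}, they use the partition function with one extra row and one extra column, as we do, and they obtain its asymptotics for their weights. Related asymptotics are in \cite{GL}.

\subsection{Plan of the paper}
Section~\ref{sec:mixed} reduces the problem to a mixed 20V/6V model and describes its paths. Section~\ref{sec:coupling} constructs the coupling. Section~\ref{sec:escape} locates the escape point of the new path, using an estimate proved in Appendix~\ref{app}. The arctic curve is obtained in Section~\ref{sec:curve}. Section~\ref{sec:concl} treats the 6V model and lists what remains open.

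Throughout, $C$ is a large constant independent of $n$ that may change from line to line. An event is \emph{negligible} if its probability is at most $Ce^{-n/C}$.

\section{From the 20V model to a mixed 20V/6V model}\label{sec:mixed}

\subsection{Integrable weights on the Kagome lattice}\label{sec:weights}
Let $s$ be $\sin$, the identity or $\sinh$. Let $\kappa>0$, with $\kappa<\pi$ in the first case. For $0<v<\kappa$ put
\[
a(v)=s(\kappa-v),\quad b(v)=s(v),\quad c=s(\kappa),\qquad
\varphi(v)=\frac{c}{a(v)b(v)}=\frac{d}{dv}\log\frac{b(v)}{a(v)} .
\]
Then $\Delta$ equals $-\cos\kappa$, $-1$ or $-\cosh\kappa$. These are the disordered, critical and antiferroelectric regimes, and together they exhaust $\Delta<1$. Note that $(\log\varphi)''>0$.

Consider two oriented lines with \emph{rapidities} $r<r'<r+\kappa$, the second crossing the first from right to left. Their crossing has weight $a(r'-r)$ if its four edges are in the same state, $b(r'-r)$ if a single path goes straight, and $c$ if a single path turns. We use two standard properties \cite{Bax}. First, the weights do not change if we reverse the first line, complement its edges and replace $r$ by $r+\kappa$. Second, suppose three lines with rapidities $r<r'<r''<r+\kappa$ form a triangle. For given outer edges, the weight summed over the three sides does not change when one line is moved across the intersection of the other two. This is the Yang--Baxter equation.

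Fix $\beta,\beta'>0$ with $u:=\beta+\beta'<\kappa$. Orient the $V$, $D$, $H$ lines south, southeast, east, with rapidities $0,\beta,u$. Shift each diagonal up by $1/4$, so that every vertex opens into a small triangle. The \emph{20V weight} of the vertex is the 6V weight of this triangle, summed over its sides. For $s=\sin$ and
\begin{equation}\label{eq:dict}
\kappa=\pi-2\eta,\qquad \beta=\tfrac12(\lambda-\eta+\mu),\qquad \beta'=\tfrac12(\lambda-\eta-\mu),
\end{equation}
these are the weights \cite[(2.3)]{DDFG}, and our range of parameters is the full admissible range \cite[(2.4)]{DDFG}.

The model has two symmetries. A half-turn followed by complementation exchanges DWBC1 with DWBC2 and $X$ with $X^*$. The reflection $x\leftrightarrow y$ exchanges $H$ with $V$ and $\beta$ with $\beta'$.

\subsection{Removing the empty diagonals}
Extend all lines to infinity, so that any two lines of different families cross. The crossings created outside the square are forced, since at each of them the two outer edges are both occupied or both empty. The \emph{mixed model} is obtained by deleting the diagonals with empty legs.

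\begin{lem}\label{lem:mixed}
The types of the vertices on the first $m$ diagonals have the same joint law in the 20V model and in the mixed model.
\end{lem}

\begin{proof}
This is half of the unraveling of \cite{DFG}. Move the empty diagonals to the northeast by Yang--Baxter moves, starting with the last one. A move preserves the law of all edges outside its triangle, so the vertices in question are not affected. Once a diagonal has left the square, its crossings are forced and it can be erased.
\end{proof}

In the same way the occupied diagonals can be expelled to the southwest. By the half-turn symmetry, it is enough to study the mixed model in the lower half of the square.

After rescaling by $n$, the crossings of the mixed model fill the triangle $\Omega$ with corners $(1,1)$, $(-1,1)$, $(1,-1)$. It consists of the unit square and two \emph{exterior triangles}, in which all edges are occupied. Let $T=\{x,y>0,\ x+y<1\}$.

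\subsection{The ``normal'' and ``shear'' paths}\label{sec:paths}
We use two orientations of the lines. The second reverses the $V$ lines, as in the shear trick of \cite{DDFG}. In each, the families are numbered by increasing rapidity $r_1<r_2<r_3$, and a time $t$ increases along all lines. ``Below'' means on the right-hand side as time increases.
\[
\begin{array}{l|c|c}
 & \text{normal} & \text{shear}\\ \hline
\text{families }1,2,3 & V,\ D,\ H & D,\ H,\ V\\
\text{rapidities} & 0,\ \beta,\ u & \beta,\ u,\ \kappa\\
\text{time }t & x-y & 2x+y\\
I=(-r_1,\kappa-r_3) & (0,\kappa-u) & (-\beta,0)\\
\text{phases }F,\ F^* & \ph E,\ \ph{HDV} & \ph V,\ \ph{HD}\\
\text{incoming legs, from below} & H^\bullet\,D^\bullet\,V^\circ & V^\circ\,H^\bullet\,D^\bullet\\
\text{outgoing legs, from below} & V^\bullet\,D^\bullet\,H^\circ & D^\bullet\,H^\circ\,V^\bullet
\end{array}
\]
Choose $X\in\{F,F^*\}$ as the \emph{vacuum}. A \emph{particle} is an edge whose state differs from its state in $X$. In the table, $\bullet$ marks the legs that carry particles when $X=F$. The marks are reversed for $X=F^*$.

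For a face $\Gamma$, let $g(\Gamma)$ be the number of particles below it on a time slice. The path $\gamma_j$ separates $\{g<j\}$ from $\{g\ge j\}$. The set $\{g=j\}$ is a \emph{channel}, with \emph{walls} $\gamma_j$ and $\gamma_{j+1}$.

We record a path by the number $\zeta$ of lines below it at time $t$. If $\{g<j\}$ or $\{g\ge j\}$ is empty, $\gamma_j$ is a \emph{dummy} path, with $\zeta\equiv0$ or $\zeta\equiv2n+m$ respectively. Let $N_i(t,\zeta)$ be the number of lines of family $i$ among the lowest $\zeta$. Along any path,
\begin{equation}\label{eq:directed}
N_1\ \text{is nondecreasing and}\ N_3\ \text{is nonincreasing.}
\end{equation}
Consecutive crossings on a line are separated by a time between $1/C$ and $C$. Finally, for $\xi\in I$ set
\[
\Theta_\xi(t,\zeta)=\sum_{i=1}^3 N_i(t,\zeta)\,\varphi(\xi+r_i).
\]
This is strictly increasing in $\zeta$. We write $\varphi_H,\varphi_D,\varphi_V$ for the three coefficients.

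\section{The tangent method as a coupling}\label{sec:coupling}

\subsection{Sweeping an auxiliary line}\label{sec:sweep}
Fix $\xi\in I$. Add an auxiliary line of rapidity $\kappa-\xi$ that runs upward along a time slice, and let $\chi\in\{0,1\}$ be its particle number. Its crossing with a line of rapidity $r$ has weight $b(\xi+r)$ if the four edges are in the same state, $c$ if the two lines exchange a particle, and $a(\xi+r)$ otherwise. All these weights are positive.

For $X=F$, prescribe $\chi=\chi_0$ at both ends, with $\chi_0=1$ in the normal orientation and $\chi_0=0$ in the shear one. For $X=F^*$ we use the same model with all states complemented.

Start with the auxiliary line across the incoming legs. Going up, $\chi$ can only rise at a $\bullet$ leg and only drop at a $\circ$ leg. The table then forces $\chi\equiv\chi_0$. So the configuration $g$ on the future side has the law of the mixed model.

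Now move the line past the crossings one at a time, in the order of their times. The current state consists of heights $g$ on its future side and $\tilde g$ on its past side, normalized so that $\tilde g-g=\chi$ along it. Each move erases the value of $g$ on one face and creates the value of $\tilde g$ on another. We sample the new value from its conditional law given all other current heights.

By the Yang--Baxter equation, the state always has the Gibbs law of the current arrangement of lines. The reversed Markov chain is given by the same rule with the line moving backward. Recording all values, we obtain two height functions with $\tilde g-g\in\{0,1\}$ everywhere. Their paths therefore interlace:
\[
\gamma_j\le\tilde\gamma_{j+1}\le\gamma_{j+1}.
\]
We call $\tilde\gamma_{j+1}$ the \emph{walker} of the channel $\{g=j\}$. It starts on a wall, which does not depend on $\xi$.

At the end the line crosses the outgoing legs. There $\chi$ can only rise at a $\circ$ leg and only drop at a $\bullet$ leg. For $X=F$, the table shows that $\chi$ is either constant or switches exactly twice. It then rises at an $H$ leg, and drops at a $V$ or $D$ leg (normal) or at a $V$ leg (shear).

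A walker ends off its walls only where $\chi$ rises. So all walkers end on a wall, except possibly in one \emph{distinguished} channel. For $X=F$ this is the channel containing the outgoing $H$ legs. For $X=F^*$ it is the one containing the outgoing $V$ legs.

\subsection{The walkers are reflected}
Contacts between paths may be attractive. The next result shows that a walker nevertheless cannot stick to a wall.

\begin{prop}\label{prop:reflect}
Fix $\xi\in I$ and $\delta>0$. Outside a negligible event, the following holds for every channel, with walls $\gamma^-\le\gamma^+$ and walker $w$, and for every time interval.
\begin{enumerate}
\item If $w-\gamma^-\ge\delta n$ throughout the interval, then $\Theta_\xi$ increases by at most $\delta n$ over it, both along $w$ and along $\gamma^-$.
\item If $\gamma^+-w\ge\delta n$ throughout the interval, then $\Theta_\xi$ decreases by at most $\delta n$ over it, both along $w$ and along $\gamma^+$.
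\end{enumerate}
\end{prop}

\begin{proof}
We prove (1) for $w$. The proof of (2) for $w$ is its mirror image. The claims for the walls follow from the reversed chain, in which $\gamma_j$ is the walker between $\tilde\gamma_j$ and $\tilde\gamma_{j+1}$. Indeed, a half-turn of the picture preserves the weights and reverses both $t$ and $\Theta_\xi$. Dummy paths need no proof.

Condition on $g$ and consider the channel $\{g=j\}$. The walker makes one step at each crossing it visits.

\emph{Free steps.} Suppose the crossing lies on neither wall. For an edge $e$ on a line of rapidity $r_e$, let
\[
\psi_\xi(e)=\frac1{a(\xi+r_e)}\prod_{\text{lines $\ell$ below }e}\frac{b(\xi+r_\ell)}{a(\xi+r_\ell)} .
\]
The walker goes from $e$ to $e'$ with probability proportional to $W(e,e')\psi_\xi(e')$, where $W$ is the weight of the crossing. Here the Yang--Baxter equation reads
\[
\sum_{e'}W(e,e')\psi_\xi(e')=a(v)\,\psi_\xi(e),
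\]
where $v$ is the difference of the two rapidities. Differentiating in $\xi$ shows that $\partial_\xi\log\psi_\xi=\Theta_\xi+O(1)$ has increments of conditional mean zero. Let $M$ be the martingale that sums these bounded increments over the free steps.

\emph{Lower steps.} Suppose only that the crossing is not on $\gamma^-$. Let $\Gamma_-,\Gamma_+,\Gamma$ be its lower, upper and future faces. Then
\[
g(\Gamma_-)=\tilde g(\Gamma_-)=j,\qquad \tilde g(\Gamma_+)\in\{j+1,j+2\},\qquad g(\Gamma)\in\{j,j+1\}.
\]
So the value $\tilde g(\Gamma)=j+1$ is allowed. Hence the walker takes the lower outgoing edge with conditional probability at least some constant $p_0>0$.

A run of $K$ such \emph{lower steps} decreases $\Theta_\xi$ by at least $(K-2)/C$. Indeed, a straight lower step passes under a line. A turning one leaves $\Theta_\xi$ unchanged and moves to a family of smaller index, which can happen at most twice.

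\emph{Escape from the upper wall.} By Azuma's inequality, $M$ oscillates by at most $\delta n/4$ outside a negligible event. So we need only control $w$ between its first and last visits to $\gamma^+$ in the interval. Number the crossings of $\gamma^+$, and let $U_k$ be the value of $\Theta_\xi$ on $\gamma^+$ just after the $k$th. Fix $k_1<k_2$ with $U_{k_2}-U_{k_1}\ge\delta n/3$. By a union bound, it suffices to show that the following event $\mathcal A$ is negligible: $w$ visits both crossings and does not touch $\gamma^-$ in between.

Call $k\in[k_1,k_2]$ a \emph{ladder index} if $U_{k'}\ge U_k+\delta'(k'-k)$ for all $k\le k'\le k_2$. The increments of $U$ are bounded and $k_2-k_1\le Cn$. So for a small constant $\delta'>0$ there are at least $n/C$ ladder indices.

At the time of a ladder index, start a \emph{trial}. It \emph{fails} at the first of the next $K$ steps that is not a lower step. If all $K$ are lower steps, it fails at the next visit to $\gamma^+$. We count only failures that occur before $w$ touches $\gamma^-$ and no later than the crossing $k_2$. After a failure, a new trial starts at the next ladder index.

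Suppose the $K$ lower steps have been made, and the failure comes after $l$ free steps. Since $w\le\gamma^+$ at the start of the trial, the ladder property forces $M$ to gain at least $(K+l)/C-C$ in these $l$ steps. By Azuma's inequality this has probability at most $Ce^{-(K+l)/C}$, with $C$ independent of $K$. Fix $K$ so that the sum over $l$ is at most $1/2$.

Given the past, a trial then fails with probability at most $1-p_0^K/2$, and the number $L$ of steps in a failed trial has an exponential tail. For a small constant $\epsilon>0$ we get, again given the past,
\[
\E\big[e^{\epsilon L};\ \text{failure}\big]\le 1-p_0^K/4 .
\]
On $\mathcal A$ all trials fail, except possibly a last one of at most $K$ steps. A trial of $L$ steps spans at most $CL$ ladder indices, so the failed trials have total length at least $n/C-C$. Hence $\mathbb P(\mathcal A)\le Ce^{-\epsilon n/C}\sum_{r\ge0}(1-p_0^K/4)^r$.
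\end{proof}

\section{One-point functions and the escape point}\label{sec:escape}

\subsection{Asymptotics of a refined 6V partition function}
Let $\alpha=\pi/\kappa$. For $s=\sinh$, let $\vartheta_1,\vartheta_4$ be the Jacobi theta functions of nome $e^{-\pi^2/\kappa}$. In the other two regimes put $\vartheta_1=\sin$ and $\vartheta_4=1$. For $-u<\xi<\kappa-u$ define
\begin{equation}\label{eq:f}
z(\xi)=\left|\frac{\vartheta_1(\alpha\xi)}{\vartheta_1(\alpha(\xi+u))}\right|,\qquad
f(\xi)=\log\frac{s(\xi+u)\,z(\xi)}{|s(\xi)|}.
\end{equation}

The even function $\vartheta_1(\alpha v)/s(v)$ is strictly log-concave on $(-\kappa,\kappa)$. This follows from the product formula for the sine and, for $s=\sinh$, from
\[
\vartheta_1(\alpha v)=\mathrm{const}\cdot e^{-v^2/\kappa}\sinh v\prod_{k\ge1}(1-e^{2v-2k\kappa})(1-e^{-2v-2k\kappa}).
\]
So $G(v)=\frac{d}{dv}\log\big(s(v)/\vartheta_1(\alpha v)\big)$ is odd and strictly increasing. We have $f'(\xi)=G(\xi+u)-G(\xi)$ and $\varphi(v)=G(v)+G(\kappa-v)$. Substituting these gives, for $\xi\in I$,
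\begin{equation}\label{eq:strict}
0<f'<\varphi_H,\qquad f'>\varphi_H-\varphi_V\ \text{(normal)},\qquad f'<\varphi_V\ \text{(shear)}.
\end{equation}

Put $\bar\xi=\kappa-u-\xi$ if $\xi>0$, and $\bar\xi=-u-\xi$ if $\xi<0$. Then $z(\xi)z(\bar\xi)=1$. Let $Z_{n+1}(\xi')$ be the 6V partition function with DWBC that has $n$ rows of rapidity $u$ and one of rapidity $u+\bar\xi$, and $n$ columns of rapidity $0$ and one of rapidity $-\xi'$. The following is proved in Appendix~\ref{app}.

\begin{prop}\label{prop:asym}
For $\xi\in I$ and $\xi'$ close to $\xi$,
\[
\limsup_{n\to\infty}\frac1n\log\frac{Z_{n+1}(\xi')}{Z_{n+1}(\xi)}\le f(\xi')-f(\xi)+\log\frac{a(\xi'+u)}{a(\xi+u)} .
\]
\end{prop}

\subsection{The escape point}
Define functions of $\xi\in I$ by
\begin{equation}\label{eq:Lambda}
\Lambda_{\ph E}=\varphi_V+\varphi_D+f',\qquad \Lambda_{\ph V}=\varphi_D+f',\qquad
\Lambda_{F^*}=\varphi_V+2\varphi_D+\varphi_H-\Lambda_F .
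\end{equation}
By \eqref{eq:strict}, $\Lambda_X$ lies strictly between the limiting final values of $\Theta_\xi/n$ on the two walls of the distinguished channel.

\begin{prop}\label{prop:exit}
Fix $\xi\in I$ and $\delta>0$. Outside a negligible event, the final value of $\Theta_\xi$ on the distinguished walker is within $\delta n$ of $n\Lambda_X(\xi)$.
\end{prop}

\begin{proof}
Put the auxiliary line in its final position. Let $\Theta$ and $\Theta^*$ be the final values for $X=F$ and $X=F^*$. Let $Y$ be the number of $H$ legs crossed with weight $b$. Up to $O(1)$, $\Theta$ equals $n(\varphi_V+\varphi_D)+Y\varphi_H$ in the normal orientation and $n\varphi_D+Y\varphi_H$ in the shear one.

\emph{The vacuum $F$.} Replace $\xi$ by $\xi'$ in the crossings with the $H$ legs only. Up to a bounded factor, this multiplies the partition function by
\begin{equation}\label{eq:tilt}
\left(\frac{a(\xi'+u)}{a(\xi+u)}\right)^{n}\E\Big[e^{\epsilon Y}\Big],\qquad \epsilon=\int_\xi^{\xi'}\varphi(v+u)\,dv .
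\end{equation}

The part of the auxiliary line that crosses the $H$ legs is now a column of rapidity $-\xi'$. The part that crosses the $V$ legs is a row of rapidity $u+\bar\xi$. They meet at the southeast corner (normal) or at the northeast corner (shear). Replace this junction by a crossing with two new domain wall legs. For each value of $\chi$ at the junction there is exactly one way to do so. The new crossing has weight $c$, or else $b(\kappa-\xi+\xi')$ (normal) or $a(\xi'-\xi)$ (shear). These weights are close to $c$.

Next expel the diagonals to the southwest. In the shear case we first erase their forced crossings with the auxiliary line. This produces a factor independent of $\xi'$, and what remains is $Z_{n+1}(\xi')$.

So \eqref{eq:tilt} equals $Z_{n+1}(\xi')/Z_{n+1}(\xi)$ up to a bounded factor. Proposition~\ref{prop:asym} gives
\[
\limsup_{n\to\infty}\tfrac1n\log\E\, e^{\epsilon Y}\le f(\xi')-f(\xi)
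\]
for $\xi'$ on both sides of $\xi$. By Chernoff's bound, the event $|Y\varphi_H-nf'(\xi)|>\delta n$ is negligible for every $\delta>0$. This is the claim for $F$.

\emph{The vacuum $F^*$.} Let $J$ be the sum of $\varphi(\xi+r)$ over all outgoing legs crossed with weight $b$. Let $J_0$ be the same sum in the initial position. Up to $O(1)$, it equals $n(\varphi_H+\varphi_D)$ (normal) or $n\varphi_V$ (shear). Reading off $J$ from the two switches of $\chi$, we find in both cases
\[
\Theta+\Theta^*=n(\varphi_V+2\varphi_D+\varphi_H)+J-J_0+O(1).
\]
For every $\xi\in I$, the partition function is that of the mixed model times the forced weights of the initial position. Compare $\xi$ with $\xi+\epsilon$ and expand the logarithms of the weights to second order. This gives $\E\, e^{\epsilon(J-J_0)}\le Ce^{Cn\epsilon^2}$ for small $\epsilon$ of either sign. So $|J-J_0|>\delta n$ is negligible, and the claim for $F^*$ follows.
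\end{proof}

\section{The arctic curve}\label{sec:curve}

For $p=(x,y)$ write $p^*=(1-x,1-y)$, and define, with $f$ as in \eqref{eq:f},
\begin{align*}
\Phi^{\rm n}_p(\xi)&=(x-1)\varphi(\xi)+(x+y-1)\varphi(\xi+\beta)+y\varphi(\xi+u)-f'(\xi), &&0<\xi<\kappa-u,\\
\Phi^{\rm s}_p(\xi)&=(1-x)\varphi(\xi+\kappa)+(x+y-1)\varphi(\xi+\beta)+y\varphi(\xi+u)-f'(\xi), &&-\beta<\xi<0 .
\end{align*}
Let $\Phi^{\rm f}$ be $\Phi^{\rm s}$ with $x\leftrightarrow y$ and $\beta\leftrightarrow\beta'$. The \emph{normal}, \emph{shear} and \emph{final portions} are the curves $\xi\mapsto P(\xi)$, where $p=P(\xi)$ solves $\Phi_p(\xi)=\Phi'_p(\xi)=0$.

Dividing by $\varphi(\xi+\beta)+\varphi(\xi+u)$ puts the first two equations $\Phi_p(\xi)=0$ in the form $y+S(\xi)(x-1)-R(\xi)=0$. Here $S'<0$ because $(\log\varphi)''>0$, so $P(\xi)$ is unique:
\[
P(\xi)=\big(1+R'/S',\ R-SR'/S'\big).
\]
Under \eqref{eq:dict} we have $\varphi(v)=\sin2\eta/(\sin v\,\sin(v+2\eta))$, and the functions $R,S$ are those of \cite[Theorem 5.1]{DDFG}.

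Say that a function $\Phi$ has a \emph{descent} if $\Phi(\xi_1)>0>\Phi(\xi_2)$ for some $\xi_1<\xi_2$. Let $\cF_{\ph E}$, $\cF_{\ph V}$, $\cF_{\ph H}$ be the open sets of points $p\in(0,1)^2$ at which $\Phi^{\rm n}_p$, $\Phi^{\rm s}_p$, $\Phi^{\rm f}_p$ respectively have a descent. Let $\cF_{X^*}=\{p^*:p\in\cF_X\}$.

\begin{thm}\label{thm:main}
Consider the 20V model with DWBC1 or DWBC2 in any of the three regimes, with any $\beta,\beta'>0$ such that $\beta+\beta'<\kappa$. Let $X$ be one of the six frozen phases.
\begin{enumerate}
\item[(i)] For every compact $\mathcal K\subset\cF_X$, with probability at least $1-Ce^{-n/C}$ all vertices in $n\mathcal K$ have type $X$.
\item[(ii)] Let $p\in(0,1)^2$ lie neither in $\cF_X$ nor on the line $x+y=1$, and let $\epsilon>0$. With probability at least $1-Ce^{-n/C}$, some vertex within distance $\epsilon n$ of $np$ is not of type $X$.
\item[(iii)] The normal, shear and final portions lie in $[0,1]^2$. Away from the sides of the square and the line $x+y=1$, they coincide with the boundaries of $\cF_{\ph E}$, $\cF_{\ph V}$ and $\cF_{\ph H}$ respectively.
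\end{enumerate}
\end{thm}

The next three subsections contain the proof.

\subsection{The scaling limit of a channel}
Fix an orientation, a vacuum $X$ and a dense sequence $\xi_1,\xi_2,\dots$ in $I$. Call $g$ \emph{$k$-regular} if, for each $i\le k$, some outcome of the sweep with $\xi=\xi_i$ satisfies the conclusions of Propositions~\ref{prop:reflect} and~\ref{prop:exit} with $\delta=1/k$. For fixed $k$, failure of $k$-regularity is negligible.

Take any sequence of $k$-regular configurations with $k,n\to\infty$. Choose a channel in each, either always distinguished or never. Divide $t$, $\zeta$ and the $N_i$ by $n$, and identify $\Omega$ with its image in the $(t,\zeta)$ plane. In the unit square,
\begin{equation}\label{eq:N}
N_H=y,\qquad N_D=\min(x+y,1),\qquad N_V=x\ \text{(normal)},\qquad N_V=1-x\ \text{(shear)}.
\end{equation}
Along a subsequence, the walls and the walkers for all $\xi_i$ converge uniformly to Lipschitz functions $\gamma^-\le w_\xi\le\gamma^+$ of $t\in[-4,4]$. They satisfy \eqref{eq:directed} and the following.
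\begin{itemize}
\item[(R1)] On an interval where $w_\xi>\gamma^-$, $\Theta_\xi$ is nonincreasing along $w_\xi$ and along $\gamma^-$. On an interval where $w_\xi<\gamma^+$, it is nondecreasing along $w_\xi$ and along $\gamma^+$.
\item[(R2)] All $w_\xi$ start at the same point, which is on a wall. In the distinguished channel, $w_\xi$ ends off the walls with $\Theta_\xi=\Lambda_X(\xi)$. In any other channel it ends on a wall.
\end{itemize}
These properties pass to limits, so such a $w_\xi$ exists for every $\xi\in I$. Let $\mathcal O=\{\gamma^-(t)<\zeta<\gamma^+(t)\}$ be the open channel, and put $\Psi_p(\xi)=\Theta_\xi(p)-\Lambda_X(\xi)$.

\begin{lem}\label{lem:channel}
If $p\in T\cap\mathcal O$, then the channel is distinguished and $\Psi_p$ has a descent. For the distinguished channel the following also hold.
\begin{enumerate}
\item Every $p\in(0,1)^2$ at which $\Psi_p$ has a descent lies in $\mathcal O$.
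\item For each $\xi\in I$ there is a point $p_\xi\in[0,1]^2$ that lies on a wall, is a limit of points of $\mathcal O$, and satisfies $\Psi_{p_\xi}(\xi)=\Psi'_{p_\xi}(\xi)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Divide $\Theta_\xi$, $\Lambda_X$ and $\Psi$ by $\varphi(\xi+r_2)$, which affects none of the claims. Then
\[
\Theta_\xi=A_1(\xi)N_1+N_2+A_3(\xi)N_3,\qquad A_1'<0<A_3',
\]
because $(\log\varphi)''>0$. By \eqref{eq:directed}, $\partial_\xi\Theta_\xi$ is nonincreasing along every path.

Level curves of $\Theta_\xi$ also satisfy \eqref{eq:directed}. Indeed, a curve along which $N_1$ decreases moves downward relative to all families, so $\Theta_\xi$ decreases along it. The argument for $N_3$ is symmetric. Inside $\Omega$, $N_1$ and $N_3$ cannot both be constant along a level curve, since $N_2$ would then be constant too. So $\partial_\xi\Theta_\xi$ is nonincreasing along a level curve, and strictly decreasing inside $\Omega$.

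\emph{Step 1: $w_\xi$ is unique, and is nondecreasing and continuous in $\xi$.} Let $w,w'$ be walkers for $\xi\le\xi'$. On an interval where $w>w'$, we have $w>\gamma^-$ and $w'<\gamma^+$. So $\Theta_\xi$ is nonincreasing along $w$, and $\Theta_{\xi'}$ is nondecreasing along $w'$. Since $\Theta_\xi-\Theta_{\xi'}$ is nondecreasing along $w'$, so is $\Theta_\xi$. Hence the difference $\Theta_\xi(w)-\Theta_\xi(w')$ cannot grow while it is positive, and $w\le w'$. This gives uniqueness and monotonicity. Continuity follows by compactness.

\emph{Step 2: a walker that enters $\mathcal O$ stays there.} While $w_\xi$ is in $\mathcal O$, (R1) says that $\Theta_\xi$ is constant along it, nondecreasing along $\gamma^+$ and nonincreasing along $\gamma^-$. So it never meets a wall again. By (R2) the channel is then distinguished, and the walker follows the level curve $\Psi(\xi)=0$.

\emph{Step 3: every point $(t_0,\zeta_0)\in T\cap\mathcal O$ lies on a walker.} Suppose not. By Step 1, all $w_\xi(t_0)$ are on the same side of $\zeta_0$, say above. Let $w$ be the limit of $w_\xi$ as $\xi\downarrow-r_1$. Consider the maximal interval around $t_0$ on which $w>\gamma^-$. There $\Theta_\xi$ is nonincreasing along $w_\xi$ and $\gamma^-$, for all $\xi$.

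As $\xi\downarrow-r_1$, $A_1\to\infty$ while $A_3$ stays bounded. So $N_1$ is nonincreasing, hence constant, along $w$ and $\gamma^-$. The two constants differ, because the point lies in $T$. The interval is therefore all of $[-4,4]$, and the channel contains both incoming and outgoing legs of family $1$. If all walkers pass below $\zeta_0$, the same holds for family $3$.

The table of Section~\ref{sec:paths} excludes this. For $H$ and $V$, the incoming and outgoing legs have opposite states. The family $D$ has index $1$ only in the shear orientation, and its legs are free of particles only for $X=\ph{HD}$. In that case the incoming ones are in the top channel and the outgoing ones in the bottom channel.

\emph{Step 4: the walker leaves the wall at the point of tangency.} In the distinguished channel, let $\tau$ be the last time at which $w_\xi$ is on a wall, and let $p_\xi=(\tau,w_\xi(\tau))$. After $\tau$ the walker follows the curve $\Psi(\xi)=0$.

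Let $p=(t,w_\xi(t))$ with $t>\tau$. For $\xi'$ slightly larger than $\xi$, the point $(t,w_{\xi'}(t))$ is in $\mathcal O$ and is not below $p$. By Step 2, $\Psi_p(\xi')\le0$. Hence $\Psi'_p(\xi)\le0$, and by continuity $\Psi'_{p_\xi}(\xi)\le0$.

For the opposite inequality, suppose $p_\xi$ is on $\gamma^+$ and take $\xi'>\xi$. Then $w_{\xi'}$ passes through $p_\xi$ and stays above $\gamma^-$ afterwards. By (R1) and (R2), $\Psi_{p_\xi}(\xi')\ge0$. If $p_\xi$ is on $\gamma^-$, the same argument gives $\Psi_{p_\xi}(\xi')\le0$ for $\xi'<\xi$. In both cases we conclude that $\Psi'_{p_\xi}(\xi)=0$.

Now let $p\in(0,1)^2$ satisfy $\Psi_p(\xi)=0$. By strict monotonicity along the level curve,
\begin{equation}\label{eq:after}
\Psi_p'(\xi)<0\iff p\text{ comes after }p_\xi,\qquad \Psi'_p(\xi)=0\iff p=p_\xi .
\end{equation}
With Steps 2 and 3, this proves the first assertion of the lemma.

For (1), suppose $\Psi_p$ has a descent and $p$ is not on a wall. All zeros of $\Psi_p$ are simple by \eqref{eq:after}, so one of them has negative derivative, and $p\in\mathcal O$. The set of points with a descent is open. If it met a wall, it would contain points outside the closed channel, which we have just excluded.

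For (2), it remains to place $p_\xi$ in the square. It lies in $\Omega$, because a walker cannot leave its wall while running along a leg. It is not on a dummy wall, where $\Theta_\xi\ne\Lambda_X(\xi)$. An exterior triangle either contains no particle, and then no true wall enters it, or has a particle on every edge of some family, and then $\mathcal O$ does not meet it. Since $p_\xi$ is on a true wall and is followed by points of $\mathcal O$, it lies in $[0,1]^2$.
\end{proof}

\subsection{The frozen regions}
Write $\Phi$ for $\Phi^{\rm n}$ or $\Phi^{\rm s}$, according to the orientation. By \eqref{eq:Lambda} and \eqref{eq:N}, for $p\in\overline T$,
\begin{equation}\label{eq:PsiPhi}
\Psi_p=\Phi_p\quad(X=F),\qquad \Psi_p=-\Phi_{p^*}\quad(X=F^*).
\end{equation}

We need the behavior of $\Phi_p$ at the ends of $I$, for $p\in(0,1)^2$. The function $\Phi^{\rm n}_p$ tends to $-\infty$ at both ends. At the right end this uses that $\varphi_H-f'$ stays bounded. The function $\Phi^{\rm s}_p$ tends to $+\infty$ at the right end. If $x+y\ne1$, it has an infinite limit at the left end, with the sign of $x+y-1$.

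So a descent of $\Phi_p$ always implies a descent of $-\Phi_p$, and the converse holds when $x+y>1$. By \eqref{eq:PsiPhi}, for both vacua, $\Psi_p$ has a descent at every $p\in\cF_X\cap\overline T$. Conversely, every $p\in T$ at which $\Psi_p$ has a descent lies in $\cF_X$.

We now prove (i) for the vertices on the first $m$ diagonals, which by Lemma~\ref{lem:mixed} we may study in the mixed model. We claim that for some $k$ and all large $n$, the conclusion holds in every $k$-regular configuration. Otherwise, take a sequence of counterexamples with $k,n\to\infty$, and pass to the limit of the distinguished channel. The offending vertices accumulate at a point of $\mathcal K\cap\overline T$. By Lemma~\ref{lem:channel}(1) this point is in $\mathcal O$. So these vertices eventually carry no particle, a contradiction.

Statement (ii) for $p\in T$ is proved in the same way. We may assume that the $\epsilon$-disc around $p$ lies in $T$. If all its vertices have type $X$, the disc lies in a single channel. For a limit of such channels, $p\in\mathcal O$. Lemma~\ref{lem:channel} then gives $p\in\cF_X$, a contradiction.

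The two orientations cover the phases $\ph E$, $\ph{HDV}$, $\ph V$ and $\ph{HD}$. The reflection $x\leftrightarrow y$ gives $\ph H$ and $\ph{DV}$. The half-turn gives the upper half of the square. This proves (i) and (ii).

\subsection{The normal, shear and final portions}
Let $p\in(0,1)^2$ be off the line $x+y=1$. The limits of $\Phi_p$ at the ends of $I$ are infinite, locally uniformly in $p$. If all zeros of $\Phi_p$ are simple, the existence of a descent is therefore locally constant near $p$. So every such point of $\partial\cF_F$ is of the form $P(\xi)$.

Conversely, fix $\xi\in I$. We show that the point $p_\xi$ of Lemma~\ref{lem:channel} lies in $\overline T$ for at least one of the two vacua.

In the normal orientation, \eqref{eq:strict} gives $\Phi_p(\xi)<0$ at $(1,0)$ and at $(0,1)$, hence on the segment between them. For $X=F^*$ we get $\Psi_p(\xi)>0$ on this segment, and so also above it. Thus $p_\xi\in\overline T$.

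In the shear orientation, $\Phi_p(\xi)$ has opposite signs at $(1,0)$ and $(0,1)$, so it vanishes at a point $q$ between them. The curves $\Psi(\xi)=0$ for $F$ and $F^*$ leave $\overline T$ at $q$ and $q^*$ respectively. By \eqref{eq:PsiPhi}, the values of $\Psi'(\xi)$ at these two points are opposite. For a vacuum where this value is at most $0$, \eqref{eq:after} shows that $p_\xi$ comes no later, so $p_\xi\in\overline T$.

By \eqref{eq:PsiPhi}, this $p_\xi$ equals $P(\xi)$ if $X=F$ and $P(\xi)^*$ if $X=F^*$. Hence $P(\xi)\in[0,1]^2$. If $p_\xi\in T$, it lies on the boundary of $\mathcal O\cap T=\cF_X\cap T$, so $P(\xi)\in\partial\cF_F$. The final portion follows by reflection. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Discussion and conclusion}\label{sec:concl}

\subsection{The arctic curve of the 6V model}
Any positive 6V weights with $\Delta<1$ are proportional to $a(u),b(u),c$ in one of our three regimes.

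\begin{thm}\label{thm:6V}
For the 6V model with DWBC and $\Delta<1$, let $\cF_{\ph E}$ be the set of $(x,y)\in(0,1)^2$ at which
\[
\xi\mapsto(x-1)\varphi(\xi)+y\varphi(\xi+u)-f'(\xi),\qquad 0<\xi<\kappa-u,
\]
has a descent. Then statements (i) and (ii) of Theorem~\ref{thm:main} hold for the empty phase, with no exception on the line $x+y=1$. Inside the square, $\cF_{\ph E}$ is bounded by the envelope of the lines on which this function vanishes.
\end{thm}

\begin{proof}
Repeat the proof in the normal orientation with no diagonal lines. All terms containing $\varphi_D$ disappear, and $\Omega$ is the square. Step 3 of Lemma~\ref{lem:channel} uses only that families $1$ and $3$ are present at the point, so the open square can replace $T$.
\end{proof}

The other three corners follow from the symmetries of the square, a mirror reflection exchanging $u$ and $\kappa-u$. This is the curve predicted in \cite{CP,CPZ}.

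\subsection{Open questions}
Theorem~\ref{thm:main} locates the frozen regions at the macroscopic scale, and we have not obtained finer information. Statement (ii) does not give a positive density of non-frozen vertices inside the curve. We do not determine the limit shape there, nor the inner phase boundary expected for $\Delta<-1$. Airy fluctuations, known for the 6V model with $c\ge\max(a,b)$ \cite{LZ}, remain open for the 20V model.

\appendix
\section{Asymptotics of the refined 6V partition function}\label{app}

\subsection{Known results}
We use three facts. The first is Izergin's formula \cite{Ize}. With rows of rapidities $u+x_i$ and columns of rapidities $-x'_j$, the DWBC partition function is
\[
\frac{\prod_{i,j}(ab)(u+x_i+x'_j)}{\prod_{i<j}s(x_j-x_i)\,s(x'_j-x'_i)}\,\det\big[\varphi(u+x_i+x'_j)\big].
\]

The second is the representation $\varphi(v)=\int e^{vy}\nu(dy)$ for $0<v<\kappa$ \cite{ZJ}. In the three regimes, $e^{\kappa y/2}\nu(dy)$ equals
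\[
\frac{\sinh((\pi-\kappa)y/2)}{\sinh(\pi y/2)}\,dy,\qquad e^{-\kappa|y|/2}dy,\qquad 2\sum_{l\in\mathbb Z}e^{-\kappa|l|}\delta_{2l}.
\]

The third is the asymptotics of the homogeneous partition function, due to Bleher and Fokin \cite{BF}, Bleher and Bothner \cite{BB}, and Bleher and Liechty \cite{BL} in the three regimes. Their parameters are $\gamma=\kappa/2$ and $t=u-\kappa/2$. For each fixed $u\in(0,\kappa)$ there are constants $C_0>0$ and $\sigma$ such that
\begin{equation}\label{eq:Bleher}
Z_k=C_0\,k^{\sigma}\,\vartheta_4(k\alpha u)\,\big(a(u)b(u)\omega(u)\big)^{k^2}(1+o(1)),\qquad
\omega(u)=\frac{\alpha\,\vartheta_1'(0)}{\vartheta_1(\alpha u)} .
\end{equation}

Let $P_k(y;u)$ be the monic orthogonal polynomials of $e^{uy}\nu(dy)$, with squared norms $h_k(u)$. Put
\[
R_k(u)=\frac{h_k(u)}{h_{k-1}(u)},\qquad Q_k(u,v)=\int P_k(y;u)\,e^{vy}\nu(dy),\qquad q_k(x)=\frac{Q_k(u,u+x)}{\sqrt{h_k(u)}} .
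\]
Confluent limits of Izergin's formula give $Z_n=(ab)(u)^{n^2}\prod_{k<n}h_k/k!^2$. With one extra row of rapidity $u+x$ and one extra column of rapidity $-x'$, a Schur complement shows that $Z_n$ is multiplied by
\begin{equation}\label{eq:Schur}
\left(\frac{(ab)(u+x)\,(ab)(u+x')}{s(x)s(x')}\right)^{n}(ab)(u+x+x')\,B_n(x,x'),
\end{equation}
where
\[
B_n(x,x')=\varphi(u+x+x')-\sum_{k<n}q_k(x)q_k(x').
\]

\subsection{One inhomogeneous line}
\begin{lem}\label{lem:q}
For nonzero $x\in(-u,\kappa-u)$, we have $\limsup_{k\to\infty}|q_k(x)|^{1/k}\le z(x)$.
\end{lem}

\begin{proof}
Differentiating the orthogonality relations gives $\partial_uP_k=-R_kP_{k-1}$. Hence
\begin{equation}\label{eq:Lax}
\partial_uQ_k=-R_kQ_{k-1},\qquad Q_k(v,v)=0\quad(k\ge1),\qquad Q_0=\varphi(v).
\end{equation}
So $|Q_k(u,v)|=\varphi(v)\int\prod_{i=1}^kR_i(u_i)\,du_i$, where the integral is over the simplex in which $u_k,\dots,u_1$ are ordered from $u$ to $v$.

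By \eqref{eq:Bleher}, $R_k/R_k^0\to1$ pointwise in $u$, where
\[
R^0_k(u)=k^2\omega(u)^2\,\frac{\vartheta_4((k+1)\alpha u)\,\vartheta_4((k-1)\alpha u)}{\vartheta_4(k\alpha u)^2}.
\]
In particular $h_k=e^{o(k)}k!^2\omega^{2k}$. With $R^0_k$ in place of $R_k$, and a different positive constant for $Q_0$, the system \eqref{eq:Lax} is solved by
\[
Q^0_k(u,v)=k!\left(\omega(u)\,\frac{\vartheta_1(\alpha(v-u))}{\vartheta_1(\alpha v)}\right)^{k}\frac{\vartheta_4(k\alpha u+\alpha v)}{\vartheta_4(k\alpha u)} .
\]
To check this, take the logarithmic derivative in $u$. With $\ell_i=\vartheta_i'/\vartheta_i$, the equation becomes the addition formula
\[
\ell_1(d)+\ell_1(e)+\ell_4(o)-\ell_4(d+e+o)=\frac{\vartheta_1'(0)\,\vartheta_1(d+e)\,\vartheta_4(e+o)\,\vartheta_4(d+o)}{\vartheta_1(d)\,\vartheta_1(e)\,\vartheta_4(o)\,\vartheta_4(d+e+o)}
\]
at $d=\alpha(v-u)$, $e=\alpha u$, $o=k\alpha u$. It remains to prove $|Q_k|\le e^{o(k)}|Q_k^0|$.

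We first show that $R_k\le Ck^2$, locally uniformly in $u$. The measure $e^{uy}\nu(dy)$ has exponential tails, and gives mass at least $e^{-C(i+1)}$ to $[4i,4i+2]$. So the normalized polynomial $\hat P=P_{k-1}/\sqrt{h_{k-1}}$ has modulus at most $e^{Ck}$ at some point of each of these intervals, for $0\le i<k$. Lagrange interpolation gives $|\hat P(y)|\le C^k(1+|y|/k)^k$. For a large constant $L$, the region $|y|>Lk$ therefore contributes at most $1$ to $\int y^2\hat P^2e^{uy}\nu(dy)$. This integral is at least $R_k$, by the minimality of $h_k$. Hence $R_k\le L^2k^2+1$.

Now fix $\epsilon>0$. By Egorov's theorem, $R_i\le e^\epsilon R_i^0$ between $u$ and $v$ for all large $i$, outside a set $\mathcal S$ of arbitrarily small measure. On the whole interval, $R_i\le CR_i^0$. The part of the simplex with at most $\epsilon k$ coordinates in $\mathcal S$ thus contributes at most $e^{C\epsilon k+O(1)}|Q_k^0|$. The rest has volume at most $C^k|\mathcal S|^{\epsilon k}/k!$, so it contributes at most $C^k|\mathcal S|^{\epsilon k}k!$. For small $|\mathcal S|$ this is less than $|Q^0_k|$ when $k$ is large. Letting $\epsilon\to0$ finishes the proof.
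\end{proof}

\subsection{Proof of Proposition~\ref{prop:asym}}
Take $x=\bar\xi$ and $x'=\xi'$ in \eqref{eq:Schur}. At $\xi'=\xi$ the factor $(ab)(u+x+x')$ vanishes, and its product with $B_n$ equals $c$. Since $z(\bar\xi)=1/z(\xi)$, it suffices to show that for $\xi'\ne\xi$ close to $\xi$,
\begin{equation}\label{eq:Bn}
|B_n(\bar\xi,\xi')|\le e^{o(n)}\big(z(\bar\xi)z(\xi')\big)^n .
\end{equation}
As $\vartheta_1$ is strictly log-concave on $(0,\pi)$, the function $z(x)$ increases strictly with $|x|$ on each side of $0$. If $|\xi'|>|\xi|$, then $z(\bar\xi)z(\xi')>1$, and \eqref{eq:Bn} follows at once from Lemma~\ref{lem:q}.

If $|\xi'|<|\xi|$, then $(\bar\xi,\xi')$ belongs to
\[
\mathcal D=\{(x,x'):\ xx'>0,\ 0<u+x+x'<\kappa\}.
\]
This is a union of two open triangles, on which $z(x)z(x')<1$. We claim that on $\mathcal D$,
\begin{equation}\label{eq:Parseval}
\varphi(u+x+x')=\sum_{k\ge0}q_k(x)q_k(x').
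\end{equation}
Near the origin this is Parseval's identity, since polynomials are dense in $L^2$ of a measure with exponential tails.

To extend it, consider the partition function of size $k+1$ with a single row of rapidity $u+x$. By Izergin's formula it is a constant times $(ab)(u+x)^{k+1}s(x)^{-k}q_k(x)$. It is also a sum of terms that are positive for real $x\in(-u,\kappa-u)$, each with $k+1$ factors from that row. Hence
\[
|q_k(x)|\le Ce^{Ck|x-x_0|}\,|q_k(x_0)|
\]
for complex $x$ near any nonzero $x_0\in(-u,\kappa-u)$. By Lemma~\ref{lem:q}, the series in \eqref{eq:Parseval} converges locally uniformly on a complex neighborhood of $\mathcal D$. The claim follows by analytic continuation.

Thus $B_n=\sum_{k\ge n}q_k(\bar\xi)q_k(\xi')$, and Lemma~\ref{lem:q} gives \eqref{eq:Bn} in this case too.\qed

\end{document}
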